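# The Conservative Bootstrap for Maxima of Sums in Arbitrary Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bootstrap inference for the maximum of $p$ sums of independent random variables requires no relation between $p$ and the sample size $n$, once the bootstrap quantile $t_\alpha^*$ is multiplied by a suitable constant $\lambda$. The only tail assumption is the one used when $p=1$: Lindeberg's condition for the individual coordinates. The critical value of $\lambda$ is $e$ for Efron's bootstrap, and $2$, $\sqrt5$ and $\sqrt{2\pi}$ for Rademacher, Mammen and Gaussian multipliers. Above it, the worst limiting coverage over all dimensions and all dependence between coordinates equals the coverage in dimension one. Below it, the worst limiting coverage is zero, already for bounded data with $\log p\gg\sqrt n$. No procedure of any kind can avoid a factor $2$. The results cover $\alpha\le0.05$ for all four schemes and $\alpha<1/2$ for Rademacher multipliers. They give valid bootstrap bands for every countable function class with a square integrable envelope, whether or not it is Donsker.

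## 1. Introduction

Let $X_1,\dots,X_n$ be independent random vectors in $\mathbb R^p$ with a common mean $\mu$, and put
$$T_n=\max_{j\le p}\frac1{\sqrt n}\sum_{i=1}^n(X_{i,j}-\mu_j).$$
Simultaneous confidence bounds, multiple tests and confidence balls in a norm all require an upper quantile of $T_n$. It is usually estimated by the $(1-\alpha)$-quantile $t_\alpha^*$ of a bootstrap version $T_n^*$. We ask what can be guaranteed when nothing is assumed about $p$.

Chernozhukov, Chetverikov and Kato (2013, 2017) justified this procedure for $n\gg(\log p)^7$. Deng and Zhang (2020) and Chernozhukov, Chetverikov, Kato and Koike (2022) lowered the exponent to $5$. For arbitrary covariance, rates near $n^{-1/2}$ were recently obtained by Lopes and Masini (2026) and Chernozhukov, Chetverikov, Kato and Koike (2026). He and Cheng (2026) reached the optimal Gaussian approximation rate $(\log p)^{3/2}/\sqrt n$ for bounded data. Deng (2020) proposed the inflated quantile $1.01\,t_\alpha^*$ and reduced the requirement to $n\gg\log p$ for bounded data whose maximum has quantiles of order $\sqrt{\log p}$. All these results restrict $p$, and they need control of the largest entry of the data matrix.

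Dimension-free results have come from concentration inequalities. Fromont (2007) compared the *expectations* of $T_n$ and $T_n^*$, and the constant in her comparison is the one that proves critical here. Arlot, Blanchard and Roquain (2010) built confidence regions for Gaussian data and for symmetric bounded data, using additive remainder terms. Maillard and Saumard (2026) developed the concentration approach further. To our knowledge, no earlier result gives coverage for a fixed multiple of the bootstrap quantile in unrestricted dimension without symmetry or boundedness.

We determine when such a guarantee holds. Each scheme has a weight variable $W$; set $\lambda_W=1/\mathbb EW^+$ and $z_\alpha=\Phi^{-1}(1-\alpha)$. Under a coordinatewise Lindeberg condition, and for the levels specified in Section 2,
$$\text{worst limiting value of }\ \mathbb P\{T_n\le\lambda t_\alpha^*\}=\begin{cases}\Phi(\lambda z_\alpha),&\lambda>\lambda_W,\\ 0,&0<\lambda<\lambda_W.\end{cases}\tag{1}$$
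The first value is also the limiting coverage for $p=1$. With bounded standardized third moments, coverage at least $1-\alpha$ therefore holds beyond a sample size that does not depend on $p$.

A Gaussian approximation of $T_n$ cannot prove (1), because it fails in this generality. We show instead that a bounded maximum behaves like a finite Gaussian maximum with an *independent random drift*. The bootstrap reproduces the Gaussian part and, on average, at least a fraction $\mathbb EW^+$ of the drift.

Section 2 states the main results and gives examples. Section 3 presents the comparison theory. Proofs are in the Appendix.

*Notation.* We write $x^\pm=\max(\pm x,0)$, $|\cdot|$ for the Euclidean norm, and $\mathbb P^*,\mathbb E^*$ for probability and expectation given the data. Inequalities between vectors are coordinatewise. Ties in a maximum are broken by the smallest index. Put $\ell(x)=x^2\min(1,|x|)$.

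## 2. Validity of the conservative bootstrap in arbitrary dimension

We consider two kinds of resampling weights, independent of the data.

*(i) Empirical bootstrap.* Here $w_i=N_i-1$, where $(N_i)$ is multinomial with $n$ trials and equal cell probabilities. The weight variable is $W\sim\mathrm{Poisson}(1)-1$.

*(ii) Multiplier bootstrap.* Here $w_i=W_i-\overline W$, where the $W_i$ are independent copies of a variable $W$ with $\mathbb EW=0$, $\mathbb EW^2=1$ and $\mathbb EW^4<\infty$. Note that $\sum_iw_iX_i=\sum_iW_i(X_i-\overline X)$.

In both cases $\sum_iw_i=0$, and
$$T_n^*=\max_{j\le p}\frac1{\sqrt n}\sum_{i=1}^nw_iX_{i,j},\qquad t_\alpha^*=\inf\big\{t:\mathbb P^*\{T_n^*>t\}\le\alpha\big\}.$$
Two-sided maxima are included by replacing $X_i$ with $(X_i,-X_i)$.

Let $\kappa_W=\mathbb E(W^+-\mathbb EW^+)^4/\mathrm{Var}(W^+)^2$. We call $\alpha>0$ *admissible* if $\alpha\le\min(0.05,\,0.45/\kappa_W)$, or if $W$ is Rademacher and $\alpha<1/2$.

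| Scheme | $\lambda_W$ | $\kappa_W$ | Admissible levels |
|---|---|---|---|
| Rademacher | $2$ | $1$ | $\alpha<1/2$ |
| Mammen (1993) | $\sqrt5$ | $2$ | $\alpha\le0.05$ |
| Gaussian | $\sqrt{2\pi}$ | $<5.5$ | $\alpha\le0.05$ |
| Empirical | $e$ | $<8.5$ | $\alpha\le0.05$ |

### 2.1. Coverage without a sample size requirement

Assume that $\sigma^2=\max_jn^{-1}\sum_i\mathrm{Var}(X_{i,j})$ is positive and finite, and define
$$L_n=\max_{j\le p}\sum_{i=1}^n\mathbb E\,\ell\Big(\frac{X_{i,j}-\mu_j}{\sigma\sqrt n}\Big).$$
The maximum is outside the expectation, so $L_n$ depends only on the laws of the individual entries. The condition $L_n\to0$ is Lindeberg's condition, uniformly in $j$. The normalization uses the *largest* variance, so small variances need no lower bound.

**Theorem 1.** *Let $\alpha$ be admissible, $\lambda>\lambda_W$ and $\eta>0$. There is $\delta>0$, depending only on $(\alpha,\lambda,\eta)$ and the scheme, such that for all $n$ and all $p$,*
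$$L_n\le\delta\quad\Longrightarrow\quad\mathbb P\{T_n\le\lambda t_\alpha^*\}\ge\Phi(\lambda z_\alpha)-\eta .$$

Let $M_q^q=\max_jn^{-1}\sum_i\mathbb E|X_{i,j}-\mu_j|^q$. For $2<q\le3$ we have $L_n\le(M_q/\sigma)^qn^{1-q/2}$. Taking $\eta=\Phi(\lambda z_\alpha)-(1-\alpha)>0$ bounds the one-sided coverage error of Deng (2020).

**Corollary 1.** *Let $\alpha$ be admissible and $\lambda>\lambda_W$. There is $C$, depending only on $(\alpha,\lambda)$ and the scheme, such that for all $n$ and $p$,*
$$\big[1-\alpha-\mathbb P\{T_n\le\lambda t_\alpha^*\}\big]^+\le CL_n\le C\frac{M_3^3}{\sigma^3\sqrt n}.$$
*The left side is zero when $n\ge C(M_3/\sigma)^6$.*

**Remark 1.** Since $\Phi(\lambda z_\alpha)>1-\alpha$, a lower quantile suffices. With Rademacher multipliers, $2.01\,t^*_{0.2}$ has limiting coverage at least $\Phi(2.01z_{0.2})>0.95$ in every dimension. For $p=1$ it exceeds the exact 95% critical value by less than 3% asymptotically.

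**Remark 2.** The constant $\delta$ comes from a compactness argument and is not explicit. We do not settle the boundary case $\lambda=\lambda_W$, nor do we find the largest possible range of $\alpha$ for each scheme.

### 2.2. Optimality of the inflation factor

Let $\mathcal P_n$ be the class of laws with i.i.d. rows in $\mathbb R^p$ such that $|X_{i,j}|\le2$ and $\mathrm{Var}(X_{i,j})\ge1$ for all $j$. On this class $L_n\le4/\sqrt n$.

**Theorem 2.** *Let $\alpha$ be admissible.*

*(a) If $(\log p)/\sqrt n\to\infty$, then*
$$\lim_{n\to\infty}\inf_{\mathcal P_n}\mathbb P\{T_n\le\lambda t_\alpha^*\}=\begin{cases}\Phi(\lambda z_\alpha),&\lambda>\lambda_W,\\0,&0<\lambda<\lambda_W.\end{cases}$$

*(b) If $(\log p)/\log n\to\infty$ and $0<\lambda<\lambda_W$, then $\mathbb P\{T_n\le\lambda t_\alpha^*\}\to0$ for a sequence of laws with i.i.d. rows, $\mathrm{Var}(X_{1,j})\ge1$ and $\sup_{n,j}\mathbb E|X_{1,j}|^s<\infty$ for every $s\ge1$.*

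Part (a) is compatible with Deng's condition $n\gg\log p$. In our example the quantiles of $T_n$ are $o((\log p)/\sqrt n)$, which is too small for his bound to apply.

Every scheme has $\lambda_W=2/\mathbb E|W|\ge2$. The next result shows that this obstruction is not specific to resampling. Let $t_\alpha$ denote the true $(1-\alpha)$-quantile of $T_n$.

**Theorem 3.** *Let $(\log p)/\sqrt n\to\infty$ and $0<\alpha<1$. There are symmetric laws $P_n^0\in\mathcal P_n$ with the following property. Any statistic $\hat t_n$, possibly randomized, with $\liminf_n\inf_{\mathcal P_n}\mathbb P\{T_n\le\hat t_n\}\ge1-\alpha$ satisfies*
$$\liminf_{n\to\infty}P_n^0\{\hat t_n>\lambda t_\alpha\}\ge1-\alpha\qquad\text{for every }\lambda<2 .$$
*Under $P_n^0$, the Rademacher bootstrap has $t_\alpha^*/t_\alpha\to1$ in probability.*

### 2.3. Examples

Let $P_n$ be the empirical measure of an i.i.d. sample $S_1,\dots,S_n$ from $P$. For a countable class $\mathcal F$, put
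$$T_n=\sup_{f\in\mathcal F}\sqrt n\,(P_nf-Pf),\qquad T_n^*=\sup_{f\in\mathcal F}\frac1{\sqrt n}\sum_iw_if(S_i).$$

**Corollary 2.** *Suppose that $\{(f-Pf)^2:f\in\mathcal F\}$ is uniformly integrable and some $f$ has positive variance. For admissible $\alpha$ and $\lambda>\lambda_W$,*
$$\liminf_{n\to\infty}\mathbb P\{T_n\le\lambda t_\alpha^*\}\ge\Phi(\lambda z_\alpha).$$

A square integrable envelope implies the integrability condition. Giné and Zinn (1990) showed that the bootstrap central limit theorem holds only for Donsker classes. Corollary 2 gives coverage with no complexity condition.

**Example 1.** In any separable Banach space with $\mathbb E\|S_1\|^2<\infty$, the inflated bootstrap gives a valid confidence ball for the mean. The central limit theorem need not hold for $S_1$.

**Example 2.** On any Polish metric space, let $P$ be nondegenerate with a finite second moment. Let $r^*$ be the conditional 95% quantile of the 1-Wasserstein distance between $P_n$ and its Efron resample. Then the ball of radius $2.72\,r^*$ around $P_n$ contains $P$ with limiting probability at least $0.95$. No assumption on the dimension of the space is needed.

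## 3. Comparison theory

Here and in the proof of Theorem 1 we replace $X_i$ by $(X_i-\mu)/(\sigma\sqrt n)$. Thus
$$T=\max_j\sum_iX_{i,j},\qquad T^*=\max_j\sum_iw_iX_{i,j},\qquad \max_j\sum_i\mathbb EX_{i,j}^2=1 .$$
Limits refer to a sequence of problems with $L_n\to0$. This forces $n\to\infty$.

### 3.1. Comparison through an out-of-sample column

The constant $\lambda_W$ has a short explanation. Let $a$ be the column of the data matrix that attains $T$, and let $J$ maximize $\sum_iw_i^+X_{i,j}$. Then
$$T^*\ge\sum_iw_i^+a_i-\sum_iw_i^-X_{i,J}.\tag{2}$$
The first sum has conditional mean $T\,\mathbb Ew_1^+$. The second involves only rows that were not used to choose $J$. It is therefore centered and behaves like a single coordinate, however large $p$ is.

Taking expectations in (2) gives Fromont's comparison. Selecting on some rows and evaluating on the others also underlies the dimension-agnostic tests of Kim and Ramdas (2024). Our difficulty is that neither $T$ nor $t_\alpha^*$ need be concentrated. We start with two lemmas that control the first sum.

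**Lemma 1.** *One can couple $(w_i)$ with i.i.d. copies $(W_i)$ of $W$ so that the following holds. Let $\chi$ be continuous at $W$ almost surely, with $|\chi(x)|\le|x|$. Then $\epsilon_n=\mathbb E\{\chi(w_i)-\chi(W_i)\}^2$ does not depend on $i$ and tends to $0$, and for every $a\in\mathbb R^n$,*
$$\mathbb E\Big[\sum_ia_i\{\chi(w_i)-\chi(W_i)\}\Big]^2\le2\epsilon_n\Big\{|a|^2+\Big(\sum_ia_i\Big)^2\Big\}.$$

**Lemma 2.** *Let $(R_{i,j})$ have independent rows, with $\mathbb E(\sum_{i\in I}R_{i,j})^2\le K^2$ for all $j$ and all $I\subset\{1,\dots,n\}$. Let $U=\max_j\sum_iR_{i,j}$, attained by the column $a$. Then $\mathbb EU^-\le K$, and $|a|\le4U^++7Y$ for some $Y\ge0$ with $\mathbb EY\le K$.*

### 3.2. A Gaussian part and an independent drift

Fix $d$ and $m$. Let $\xi_i\in\mathbb R^d$ and $R_i\in\mathbb R^p$ be centered functions of $X_i$ such that
$$\sum_i\mathbb E\xi_i\xi_i^\top=I_d,\quad\sum_i\mathbb E\ell(|\xi_i|)\to0,\quad\max_j\sum_i\mathbb ER_{i,j}^2\le1,\quad\sum_i\mathbb E\xi_iR_{i,j}=0\ \ \forall j.\tag{3}$$
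Partition $\{1,\dots,p\}$ into nonempty cells $\mathcal C_1,\dots,\mathcal C_m$. Put
$$G=\sum_i\xi_i,\qquad U_c=\max_{j\in\mathcal C_c}\sum_iR_{i,j},$$
and let $(a_{i,c})_{i\le n}$ be the column of $R$ that attains $U_c$.

**Proposition 1.** *Under (3):*

*(i) $\sum_i\xi_ia_{i,c}=o_P(1+|U_c|)$ for every $c$;*

*(ii) in every subsequential limit law of $(G,U)$ on $\mathbb R^d\times[-\infty,\infty]^m$, the vector $G$ is standard Gaussian and independent of $U$.*

Thus orthogonality to each residual column gives asymptotic independence from their maxima, with no bound on the number of columns. The proof combines a change of measure, as in Le Cam's third lemma, with a coupling that alters a vanishing fraction of the rows. For Gaussian processes, an approximation of suprema by finite maxima with deterministic drifts appears in De, Nadimpalli, O'Donnell and Servedio (2024).

### 3.3. Comparison of Gaussian maxima with drift

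The bootstrap perturbs the drift by a centered weighted sum. The next two lemmas show that this does not lower the upper quantiles.

**Lemma 3.** *Let $\mathbb EY=0$. The inequality*
$$\mathbb E\,\Phi(z+Y)\le\Phi(z)\tag{4}$$
*holds if $Y$ is symmetric and $z\ge0$. It also holds if $\mathbb EY^4\le\kappa(\mathbb EY^2)^2<\infty$, $z\ge1.62$ and $\Phi(-z)\le0.459/\kappa$.*

**Lemma 4.** *Let $z>0$ and $1\le\lambda_0\le\lambda'$. Let $\Gamma\in\mathbb R^m$ be centered Gaussian with variances at most $1$. Let $A\in\mathbb R^m$ be independent of $\Gamma$, and suppose that (4) holds for every $Y=\langle b,A\rangle$, $b\in\mathbb R^m$. Then for $u\in\mathbb R^m$ and $t\ge z$,*
$$\mathbb P\Big\{\max_c\Big(\Gamma_c+\frac{u_c}{\lambda_0}+A_c\Big)\le t\Big\}>\Phi(z)\quad\Longrightarrow\quad\mathbb P\Big\{\max_c(\Gamma_c+u_c)\le\lambda't\Big\}\ge\Phi(\lambda'z).$$

The proofs use the following classical facts, where $\gamma$ is standard Gaussian measure. See Ledoux and Talagrand (1991) for (F3) and (F4).

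- **(F1) Lindeberg's theorem.** In a fixed dimension, let $Y_i$ be independent and centered, with $\sum_i\mathbb E|Y_i|^2$ bounded and $\sum_i\mathbb E\ell(|Y_i|)\to0$. Then the bounded Lipschitz distance between $\sum_iY_i$ and the centered Gaussian law with the same covariance tends to $0$. Also $\max_i|Y_i|\to0$ and $\sum_i(Y_iY_i^\top-\mathbb EY_iY_i^\top)\to0$ in probability.
- **(F2) Ehrhard's (1983) inequality.** $\Phi^{-1}\circ\gamma$ is concave under Minkowski convex combinations of convex sets.
- **(F3) Gaussian isoperimetry.** If $\gamma(K)\ge\Phi(z)$, the closed $r$-neighborhood of $K$ has measure at least $\Phi(z+r)$.
- **(F4) Sudakov's inequality, with concentration.** Suppose $N$ centered jointly Gaussian variables have variances at most $1$ and mutual $L^2$ distances at least $r$. Then their maximum has median at least $cr\sqrt{\log N}-1$, where $c>0$ is absolute.

## References

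Arlot, S., Blanchard, G. and Roquain, E. (2010). Some nonasymptotic results on resampling in high dimension, I. *Ann. Statist.* 38, 51–82.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* 41, 2786–2819.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Central limit theorems and bootstrap in high dimensions. *Ann. Probab.* 45, 2309–2352.

Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2022). Improved central limit theorem and bootstrap approximations in high dimensions. *Ann. Statist.* 50, 2562–2586.

Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

De, A., Nadimpalli, S., O'Donnell, R. and Servedio, R. (2024). Sparsifying suprema of Gaussian processes. Preprint.

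Deng, H. (2020). Slightly conservative bootstrap for maxima of sums. arXiv:2007.15877.

Deng, H. and Zhang, C.-H. (2020). Beyond Gaussian approximation: bootstrap for maxima of sums of independent random vectors. *Ann. Statist.* 48, 3643–3671.

Ehrhard, A. (1983). Symétrisation dans l'espace de Gauss. *Math. Scand.* 53, 281–301.

Fromont, M. (2007). Model selection by bootstrap penalization for classification. *Mach. Learn.* 66, 165–207.

Giné, E. and Zinn, J. (1990). Bootstrapping general empirical measures. *Ann. Probab.* 18, 851–869.

He, H. and Cheng, G. (2026). The optimal rate in the high-dimensional central limit theorem for rectangles. arXiv:2612.19649.

He, S., Zhang, J. and Zhang, S. (2010). Bounding probability of small deviation: a fourth moment approach. *Math. Oper. Res.* 35, 208–232.

Kim, I. and Ramdas, A. (2024). Dimension-agnostic inference using cross U-statistics. *Bernoulli* 30, 683–711.

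Landau, H. J. and Shepp, L. A. (1970). On the supremum of a Gaussian process. *Sankhyā A* 32, 369–378.

Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces.* Springer.

Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

Maillard, G. and Saumard, A. (2026). Concentration of the bootstrap empirical process, with applications to statistical inference. arXiv:2603.29415.

Mammen, E. (1993). Bootstrap and wild bootstrap for high dimensional linear models. *Ann. Statist.* 21, 255–285.

## Appendix A. Proofs for Section 2

### A.1. Proof of Theorem 1

Suppose the theorem fails. Then there is a sequence of problems with $L_n\to0$ and
$$\mathbb P\{T>\lambda t^*\}\ge1-\Phi(\lambda z_\alpha)+\eta,\tag{5}$$
where $t^*=t^*_\alpha$. Every subsequence also satisfies (5), so we may pass to subsequences freely.

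**Step 0: constants.** For $M>0$ put
$$\psi(x)=x\mathbf 1\{-M\le x\le0\},\qquad\chi(x)=x-\psi(x),\qquad V_i=\chi(W_i),\qquad\lambda_0=1/\mathbb EV_1 .$$
As $M\to\infty$, $\chi(W)\to W^+$ in $L^4$. A linear combination of the $V_i-\mathbb EV_i$ has kurtosis at most the larger of $3$ and the kurtosis of $V_1$. In the Rademacher case it is symmetric when $M>1$.

By admissibility and Lemma 3, we can fix $M$, $\alpha'\in(\alpha,1/2)$ and $\lambda'$ so that, with $z=z_{\alpha'}$:

- $\mathbb P\{W=-M\}=0$ and $\mathbb E\psi(W)^2>0$;
- $2\le\lambda_0<\lambda'<\lambda$ and $\Phi(\lambda'z)\ge\Phi(\lambda z_\alpha)-\eta/5$;
- (4) holds for every linear combination $Y$ of the $V_i-\mathbb EV_i$.

Applying (4) to $-sY$ and letting $s\to\infty$ gives, for all such $Y$,
$$\mathbb P\{Y\ge0\}\ge\alpha'.\tag{6}$$
Finally, choose $\varepsilon\in(0,1)$ and then $\rho\in(0,1)$ so that
$$(2\lambda'+2)\varepsilon\le(\lambda-\lambda')z,\qquad\frac{\rho^2}{\varepsilon^2}+\frac{2(2M+1)\rho}{\varepsilon(\alpha'-\alpha)}\le\frac\eta5.\tag{7}$$

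**Step 1: large values of $T$ are covered.** We show that for some $K$,
$$\limsup\mathbb P\{T>\lambda t^*,\ T>K\}\le\eta/5.\tag{8}$$
Let $a$ be the column attaining $T$, and let $J$ maximize $\sum_i\chi(w_i)X_{i,j}$. As in (2),
$$T^*\ge\sum_i\chi(w_i)a_i+\sum_i\psi(w_i)X_{i,J}.$$
Given $w$, the index $J$ is independent of the rows with $\psi(w_i)\ne0$. So the last sum has second moment at most $M^2$. Lemma 2 gives $|a|=O_P(1+|T|)$, and then Lemma 1 gives
$$T^*\ge\frac T{\lambda_0}+\sum_i(V_i-\mathbb EV_i)a_i-E_n,\qquad E_n=O_P(1)+o_P(|T|).$$

Put $\varepsilon_1=(1/\lambda_0-1/\lambda)/2$, and choose $K>0$ with
$$\limsup\mathbb P\{E_n>\varepsilon_1(K+|T|)\}\le(\alpha'-\alpha)\eta/5 .$$
By Markov's inequality, $\mathbb P^*\{E_n>\varepsilon_1(K+|T|)\}<\alpha'-\alpha$ outside an event of probability $\eta/5+o(1)$. In that case (6) yields
$$\mathbb P^*\{T^*\ge T/\lambda_0-\varepsilon_1(K+|T|)\}>\alpha .$$
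Hence $t^*\ge T/\lambda_0-\varepsilon_1(K+|T|)$, which is at least $T/\lambda$ when $T>K$. This proves (8).

**Step 2: the columns are totally bounded.** For an array $x=(x_i)$ of centered functions of the respective rows, put $\|x\|^2=\sum_i\mathbb Ex_i^2$.

Take any fixed number of columns, whose indices may vary with $n$. By Lemma 1 and (F1), the conditional law of their bootstrap sums is within $o_P(1)$, in bounded Lipschitz distance, of the Gaussian law with the true covariance. Applied to one column of norm $1$, this gives $t^*\ge z_\alpha-o_P(1)$. In particular,
$$\mathbb P\{t^*\ge z\}\to1.\tag{9}$$

Suppose that, for some $r>0$, the largest number of $r$-separated columns tends to infinity along a subsequence. Since $\alpha<1/2$, the same approximation and (F4) give $t^*\to\infty$ in probability. Then (8) contradicts (5). Therefore, for every $r>0$, the size of an $r$-separated set of columns is bounded along the sequence.

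**Step 3: decomposition.** Select columns successively, each at distance greater than $\rho$ from the span of those already selected, until none is left. Their number $d\ge1$ is bounded by Step 2, so we may assume it is constant. Orthonormalizing them gives $\xi_i\in\mathbb R^d$ with $\sum_i\mathbb E\xi_i\xi_i^\top=I_d$. Orthogonal projection gives
$$X_{i,j}=\langle v_j,\xi_i\rangle+R_{i,j},\qquad|v_j|\le1,\qquad\|R_{\cdot,j}\|\le\rho .$$

The Gram–Schmidt coefficients are bounded in terms of $d$ and $\rho$. So each coordinate of $\xi_i$, and each $R_{i,j}$, is a combination of at most $d+1$ entries of $X_i$ with bounded coefficients. Thus (3) holds, and also
$$\max_j\sum_i\mathbb E\ell(R_{i,j})\to0.\tag{10}$$

Put $\tau=\rho/\sqrt d$. By Step 2, the columns can be partitioned into a bounded number $m$ of cells of diameter at most $\tau$. Choose $j_c\in\mathcal C_c$ and write $v_{(c)}=v_{j_c}$. For $j\in\mathcal C_c$, both $|v_j-v_{(c)}|$ and $\|R_{\cdot,j}-R_{\cdot,j_c}\|$ are at most $\tau$.

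Define $G$, $U_c$ and $a_{i,c}$ as in Section 3.2. Along a subsequence, $m$ is constant, $v_{(c)}\to v^\infty_{(c)}$ for each $c$, and $(G,U)$ converges in law. We have
$$T\le\max_c\{\langle v_{(c)},G\rangle+U_c\}+\tau|G|,\qquad\mathbb E(\tau|G|)^2=\rho^2.\tag{11}$$
Moreover, $\sum_iR_{i,j_c}\le U_c\le T+|G|$. Hence there is $K'$ such that the event $\Omega=\{\max_c|U_c|\le K'\}$ satisfies
$$\limsup\mathbb P(\{T\le K\}\setminus\Omega)\le\eta/5.\tag{12}$$

**Step 4: a lower bound for $T^*$.** Put $G^*=\sum_iw_i\xi_i$ and
$$T^\flat=\max_c\Big\{\langle v_{(c)},G^*\rangle+\sum_i\chi(w_i)a_{i,c}\Big\}.$$
We claim that there is $\Delta\ge0$ with
$$T^\flat\le T^*+\Delta,\qquad\limsup\mathbb E\min(\Delta,1)\le(2M+1)\rho.\tag{13}$$

Let $J_c$ maximize $\sum_i\chi(w_i)R_{i,j}$ over $j\in\mathcal C_c$, and call the maximum $U_c^*$. Put $Z_c=\sum_i\psi(w_i)R_{i,J_c}$. Evaluating $T^*$ at the columns $J_c$ gives
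$$T^*\ge\max_c\{\langle v_{(c)},G^*\rangle+U_c^*+Z_c\}-\tau|G^*| .$$
Since $U_c^*\ge\sum_i\chi(w_i)a_{i,c}$, the first part of (13) holds with $\Delta=\Delta_0+\tau|G^*|$, where
$$\Delta_0=\Big[\max_c\{\langle v_{(c)},G^*\rangle+U_c^*\}-\max_c\{\langle v_{(c)},G^*\rangle+U_c^*+Z_c\}\Big]^+ .$$
Because $\mathbb Ew_i^2\le1$, we have $\mathbb E\tau|G^*|\le\rho$. It remains to bound $\Delta_0$.

Condition on the $\sigma$-field $\mathcal H$ generated by $w$ and the rows with $w_i\notin[-M,0]$. It determines $J_c$, $U_c^*$ and $G^*-G'$, where $G'=\sum_i\psi(w_i)\xi_i$. Given $\mathcal H$, the vector $(G',Z)\in\mathbb R^{d+m}$ is a sum of independent centered vectors. By (3), (10) and $|\psi|\le M$, it satisfies the hypotheses of (F1) uniformly.

The variable $\min(\Delta_0,1)$ is a bounded function of $(G',Z)$ with an absolute Lipschitz constant. It is at most $|Z_{\hat c}|$, where $\hat c=\hat c(G')$ attains the first maximum in $\Delta_0$. Let $(\widetilde G,\widetilde Z)$ be centered Gaussian with the conditional covariance of $(G',Z)$. Then
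$$\mathbb E[\min(\Delta_0,1)\mid\mathcal H]\le\mathbb E\big[|\widetilde Z_{\hat c(\widetilde G)}|\ \big|\ \mathcal H\big]+o(1).\tag{14}$$

Put $\nu=\mathbb E\psi(W)^2>0$. For constants $b_i$ with $\sum_i|b_i|=O(1)$ and $\max_i|b_i|\to0$, Lemma 1 and Chebyshev's inequality give $\sum_i\{\psi(w_i)^2-\nu\}b_i\to0$ in probability. By (3), therefore,
$$\Sigma:=\sum_i\psi(w_i)^2\,\mathbb E\xi_i\xi_i^\top\to\nu I_d,\qquad\sum_i\psi(w_i)^2\,\mathbb E\xi_iR_{i,j_c}\to0$$
in probability. So $\sum_i\psi(w_i)R_{i,j_c}$ is asymptotically uncorrelated with $G'$, given $\mathcal H$. Its difference from $Z_c$ has conditional standard deviation at most $M\tau$.

Gaussian regression now gives
$$\widetilde Z_c=\langle b_c,\Sigma^{-1/2}\widetilde G\rangle+Z_c^\perp,\qquad\max_c|b_c|\le M\tau+o_P(1).$$
Here $Z^\perp$ is independent of $\widetilde G$, and each of its coordinates has standard deviation at most $M\rho$. Since $\hat c$ depends only on $\widetilde G$, the right side of (14) is at most
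$$M\tau\sqrt d+M\rho+o_P(1)=2M\rho+o_P(1).$$
The left side of (14) is bounded by $1$, so taking expectations proves (13).

**Step 5: the conditional law of $T^\flat$.** All estimates in this step are on $\Omega$. Write $a_i=(a_{i,c})_c\in\mathbb R^m$ and $A=\sum_i(V_i-\mathbb EV_i)a_i$. By Lemma 2, Proposition 1(i) and (F1),
$$\sum_i|a_i|^2=O_P(1),\quad\sum_i\xi_ia_i^\top=o_P(1),\quad\max_i|\xi_i|=o_P(1),\quad\sum_i\xi_i\xi_i^\top=I_d+o_P(1).$$
By Lemma 1,
$$G^*=\sum_iW_i\xi_i+o_P(1),\qquad\sum_i\chi(w_i)a_i=U/\lambda_0+A+o_P(1).$$

Let $g$ be standard Gaussian in $\mathbb R^d$ and independent of everything else. Given the data, $(\sum_iW_i\xi_i,A)$ is within $o_P(1)$ of $(g,A)$ in bounded Lipschitz distance. To see this, put $s=\max_i|\xi_i|^{1/2}$ and $I=\{i:|a_i|>s\}$. Then
$$\sum_{i\in I}|\xi_i|^2\le s^2\sum_i|a_i|^2=o_P(1),$$
so the terms in $I$ can be dropped from $\sum_iW_i\xi_i$. The terms outside $I$ in the two sums jointly satisfy (F1). Their cross-covariance is $\mathrm{Cov}(W_1,V_1)\sum_{i\notin I}\xi_ia_i^\top=o_P(1)$. They are also conditionally independent of the part of $A$ indexed by $I$. This proves the approximation.

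Put $\Gamma_c=\langle v^\infty_{(c)},g\rangle$. Using Lipschitz approximations of indicators, we obtain, uniformly in $t$,
$$\mathbb P^*\{T^\flat\le t\}\le\mathbb P^*\Big\{\max_c(\Gamma_c+U_c/\lambda_0+A_c)\le t+\varepsilon\Big\}+o_P(1).\tag{15}$$

**Step 6: conclusion.** For $u\in\mathbb R^m$, let $\theta(u)$ be the $\Phi(\lambda'z)$-quantile of $\max_c(\Gamma_c+u_c)$. The function $\theta$ is Lipschitz.

By (13) and Markov's inequality, $\mathbb P^*\{\Delta>\varepsilon\}\le(\alpha'-\alpha)/2$ outside an event of probability at most
$$\frac{2(2M+1)\rho}{\varepsilon(\alpha'-\alpha)}+o(1).$$
When this bound holds, $\mathbb P^*\{T^\flat\le t^*+\varepsilon\}\ge\Phi(z)+(\alpha'-\alpha)/2$. By (9) and (15), Lemma 4 then applies on $\Omega$ with $u=U$ and $t=t^*+2\varepsilon$, apart from an event of probability $o(1)$. It gives
$$\theta(U)\le\lambda'(t^*+2\varepsilon).$$

Suppose in addition that $T>\lambda t^*$, $t^*\ge z$ and $\tau|G|\le\varepsilon$. Then (11) and the first inequality in (7) give
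$$\max_c\{\langle v_{(c)},G\rangle+U_c\}\ge\lambda't^*+(\lambda-\lambda')z-\varepsilon\ge\theta(U)+\varepsilon.\tag{16}$$
The event that $\Omega$ occurs and the first expression in (16) is at least the last is a closed condition on $(G,U,(v_{(c)}))$. By Proposition 1(ii) and the portmanteau theorem, its probability has upper limit at most $1-\Phi(\lambda'z)$.

Adding the exceptional probabilities from (8), (12) and (7), we obtain
$$\limsup\mathbb P\{T>\lambda t^*\}\le1-\Phi(\lambda'z)+\frac{3\eta}5\le1-\Phi(\lambda z_\alpha)+\frac{4\eta}5 .$$
This contradicts (5). $\square$

### A.2. Proof of Theorem 2

For $\lambda>\lambda_W$, Theorem 1 gives the lower bound in (a). Taking all coordinates equal to one Rademacher variable gives the matching upper bound.

For $\lambda<\lambda_W$, take
$$X_{i,j}=\epsilon_i+bD_i(B_{i,j}-q),$$
where $\epsilon_i$ is Rademacher, $D_i\sim\mathrm{Bernoulli}(k/n)$, $B_{i,j}\sim\mathrm{Bernoulli}(q)$, and all these variables are independent. We require
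$$k\to\infty,\qquad q\to0,\qquad bk/\sqrt n\to\infty,\qquad k\log(1/q)=o(\log p).\tag{17}$$

Let $r\le n^{1/4}$ tend to infinity slowly enough. For (a), use $b=1$, $k=r\sqrt n$ and $q=1/r$. For (b), use $b=\sqrt n$, $k=r$ and $q=n^{-r}$. Both choices satisfy (17). The first belongs to $\mathcal P_n$. For the second, $\mathbb E|bD_i(B_{i,j}-q)|^s\le2n^{s/2}q\to0$ for every $s\ge1$.

The number of active rows is $N=\sum_iD_i=k(1+o_P(1))$. Since $pq^{2k}\to\infty$, with probability tending to one some column has $B_{i,j}=1$ on all active rows. Hence $\sqrt n\,T_n=bk(1+o_P(1))$.

On the other hand, by Lemma 1 and the law of large numbers,
$$\sqrt n\,T_n^*\le\Big|\sum_iw_i\epsilon_i\Big|+b\sum_iD_i(w_i^++q|w_i|)=bk\{\mathbb EW^++o_P(1)\}.$$
By Markov's inequality, the same upper bound holds for $\sqrt n\,t_\alpha^*$. Since $\lambda\,\mathbb EW^+<1$, the coverage tends to zero. $\square$

### A.3. Proof of Theorem 3

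Take $k$ and $q$ as in the proof of Theorem 2(a). For $S\subset\{1,\dots,p\}$, let $P^S$ be the law of
$$X_{i,j}=\epsilon_i+D_i\epsilon_{i,j}.$$
The signs $\epsilon_{i,j}$ are independent. They equal $+1$ with probability $q$ if $j\in S$, and with probability $1/2$ otherwise. Every $P^S$ belongs to $\mathcal P_n$.

Put $P_n^0=P^\emptyset$. Let $\overline P$ be the mixture in which each $j$ belongs to $S$ independently with probability $\pi=p^{-2/3}$. Given $(\epsilon_i,D_i)_i$ with $N\le2k$, the columns are independent under both $\overline P$ and $P_n^0$. The conditional chi-square divergence is therefore at most
$$(1+\pi^22^N)^p-1\le\exp(p^{-1/3}4^k)-1\to0 .$$
So the total variation distance between $\overline P$ and $P_n^0$ tends to zero.

Under the mixture, $p\pi q^{2k}\to\infty$. Thus, with probability tending to one, some $j\in S$ has $\epsilon_{i,j}=1$ on all active rows. That column has mean $(2q-1)k/n$, so
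$$\sqrt n\,T_n\ge\sum_i\epsilon_i+N+(1-2q)k=2k(1+o_P(1)).$$
Uniform coverage then forces $\sqrt n\,\hat t_n\ge(2-\varepsilon)k$ with $\overline P$-probability at least $1-\alpha-o(1)$, for each $\varepsilon>0$. The same bound holds under $P_n^0$.

Under $P_n^0$, any prescribed pattern of signs on the active rows occurs in some column with probability tending to one. Hence $\sqrt n\,T_n/k\to1$ in probability, and $\sqrt n\,t_\alpha/k\to1$. This proves the first assertion. For Rademacher multipliers, the same observation gives, with probability tending to one,
$$\sqrt n\,T_n^*=\sum_iw_i\epsilon_i+\sum_iD_i|w_i|=k(1+o_P(1)).$$
This proves the second assertion. $\square$

### A.4. Proof of Corollary 2

Enumerate $\mathcal F$, and let $T_n^{(p)}$ and $t_\alpha^{*(p)}$ refer to its first $p$ members. Uniform integrability makes their Lindeberg ratios tend to zero as $n\to\infty$, uniformly over all large $p$. For fixed $n$, we have $T_n^{(p)}\uparrow T_n$ and $t_\alpha^{*(p)}\le t_\alpha^*$. By Fatou's lemma,
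$$\mathbb P\{T_n>\lambda t_\alpha^*\}\le\liminf_{p\to\infty}\mathbb P\{T_n^{(p)}>\lambda t_\alpha^{*(p)}\}.$$
Theorem 1 finishes the proof. $\square$

## Appendix B. Proofs for Section 3

### B.1. Proof of Lemma 1

For multipliers, $w_i-W_i=-\overline W$ has second moment $1/n$.

For the empirical bootstrap, throw balls independently and uniformly into $n$ boxes. Let $N_i$ count the balls in box $i$ among the first $n$. Let $W_i+1$ count those among the first $\Pi$, where $\Pi\sim\mathrm{Poisson}(n)$ is independent of the throws. The $W_i$ are then i.i.d. copies of $W$. Given $\Pi$, the variable $|w_1-W_1|$ is binomial with parameters $|\Pi-n|$ and $1/n$. So $\mathbb E(w_1-W_1)^2\le n^{-1/2}+n^{-1}$.

In both cases the pairs $(w_i,W_i)$ are exchangeable. Continuous mapping and uniform integrability give $\epsilon_n\to0$. With $\Delta_i=\chi(w_i)-\chi(W_i)$, exchangeability gives
$$\mathbb E\Big(\sum_ia_i\Delta_i\Big)^2=(\epsilon_n-\mathbb E\Delta_1\Delta_2)|a|^2+\mathbb E\Delta_1\Delta_2\Big(\sum_ia_i\Big)^2 .$$
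Since $|\mathbb E\Delta_1\Delta_2|\le\epsilon_n$, the bound follows. $\square$

### B.2. Proof of Lemma 2

The first assertion follows from $U\ge\sum_iR_{i,1}$.

Let $I$ be a uniformly random subset of the rows, independent of $R$. Let $U'=\max_j\sum_{i\notin I}R_{i,j}$, attained at $J'$, and put $Y=\mathbb E[(U'-U)^+\mid R]$. We have $U\ge U'+\sum_{i\in I}R_{i,J'}$. Given $I$, the index $J'$ is independent of the rows in $I$. Hence $\mathbb EY\le K$.

Put $\epsilon_i=1-2\cdot\mathbf 1\{i\in I\}$. Evaluating $U'$ at the column $a$ gives
$$U'-U\ge-\sum_{i\in I}a_i=\frac12\Big(\sum_i\epsilon_ia_i-U\Big).$$
Khintchine's inequality gives $\mathbb E[(\sum_i\epsilon_ia_i)^+\mid R]\ge|a|/(2\sqrt3)$. Therefore $|a|\le2\sqrt3\,U^++4\sqrt3\,Y$. $\square$

### B.3. Proof of Proposition 1

**The tilted law.** Fix $h\in\mathbb R^d$. Let $\zeta_i$ be the centered version of $\langle h,\xi_i\rangle\mathbf 1\{|\langle h,\xi_i\rangle|\le\delta/2\}$, where $\delta=\delta_n\le1/2$ tends to zero slowly enough. By (3),
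$$|\zeta_i|\le\delta,\qquad\sum_i\mathbb E\zeta_i^2\le|h|^2,\qquad\sum_i\mathbb E(\zeta_i-\langle h,\xi_i\rangle)^2\to0.\tag{18}$$
Orthogonality and the Cauchy–Schwarz inequality then give
$$\max_j\Big|\sum_i\mathbb E\zeta_iR_{i,j}\Big|\to0,\qquad\max_j\sum_i|\mathbb E\zeta_iR_{i,j}|\le|h|.\tag{19}$$

Let $P_i$ be the law of $X_i$, and define the probability measures
$$Q_i=(1+\zeta_i)P_i,\qquad H_i=\Big(1-\frac{1-\delta}\delta\,\zeta_i\Big)P_i .$$
Both are bounded by $2P_i$, and $P_i=(1-\delta)Q_i+\delta H_i$.

**The coupling.** Draw independent rows $X_i^\circ\sim Q_i$. Mark each row independently with probability $\delta$, and replace each marked row by a fresh draw from $H_i$. The result has the law of the data, and we call it $X$.

The coupling can also be read in reverse. Given $X$, row $i$ is marked with probability
$$\pi_i=\delta-(1-\delta)\zeta_i(X_i)\in[0,2\delta],$$
independently over $i$. If it is marked, $X_i^\circ$ is a fresh draw from $Q_i$.

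Fix a cell and omit its index. Let $(U,a)$ and $(U^\circ,a^\circ)$ be the maximum and the maximizing column for $X$ and $X^\circ$. Lemma 2 applies to both samples with $K^2=2+|h|^2$. With $r=1+|U|+|U^\circ|$, it gives
$$|a|+|a^\circ|=O_P(r),\qquad(U^\circ)^-=O_P(1).$$

**Two inequalities.** Evaluate the residual sum of $X$ at the index maximizing for $X^\circ$. Given $X^\circ$, its difference from $U^\circ$ has mean $-\delta U^\circ+o(1)$, by (19). Its conditional variance is at most $2\delta(|a^\circ|^2+2)$. Thus
$$U\ge U^\circ-o_P(r).\tag{20}$$

Next evaluate the residual sum of $X^\circ$ at the index $J$ maximizing for $X$. Given $X$, its difference from $U$ has mean
$$\sum_i\pi_i\big(\mathbb E\zeta_iR_{i,j}\big|_{j=J}-a_i\big)=-\delta U+(1-\delta)\sum_i\zeta_ia_i+O(\delta|h|).$$
Its conditional variance is at most $4\delta(|a|^2+2)$. Thus
$$U^\circ\ge U+(1-\delta)\sum_i\zeta_ia_i-o_P(r).\tag{21}$$

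Inequality (20) and $(U^\circ)^-=O_P(1)$ imply $r=O_P(1+|U|)$. Adding (20) and (21) then gives $\sum_i\zeta_ia_i\le o_P(1+|U|)$. This statement concerns $X$ alone. Replacing $h$ by $-h$ changes the sign of $\zeta_i$, so
$$\sum_i\zeta_ia_i=o_P(1+|U|).$$
By (18) and $|a|=O_P(1+|U|)$, we may replace $\zeta_i$ by $\langle h,\xi_i\rangle$. This proves (i).

**Independence.** Returning to (20) and (21), we find that $U_c^\circ=U_c+o_P(1+|U_c|)$ for every cell. Hence $\mathbb EF(U^\circ)-\mathbb EF(U)\to0$ for every continuous $F$ on $[-\infty,\infty]^m$.

Also $\mathbb EF(U^\circ)=\mathbb E[\Lambda F(U)]$, where $\Lambda=\prod_i(1+\zeta_i)$. By (18) and (F1),
$$\mathbb E\Lambda^2\le e^{|h|^2},\qquad\log\Lambda=\langle h,G\rangle-|h|^2/2+o_P(1).$$
In any limit law, $G$ is standard Gaussian by (F1). Uniform integrability of $\Lambda$ gives, in that law,
$$\mathbb E\big[F(U)e^{\langle h,G\rangle}\big]=e^{|h|^2/2}\,\mathbb EF(U)\qquad\text{for all }h\text{ and }F .$$
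Uniqueness of Laplace transforms proves (ii). $\square$

### B.4. Proof of Lemma 3

For symmetric $Y$, use $\Phi(z+y)+\Phi(z-y)\le2\Phi(z)$, which holds for $z\ge0$.

For the second assertion, put $f(x)=\Phi(x-z)$, $\beta=\Phi(-z)$ and $b=\Phi'(z)$. After replacing $Y$ by $-Y$, we must show $\mathbb Ef(Y)\ge\beta$. We have $\beta<0.053$ and $b<0.108$. Mills' inequalities give $b/(2z)\le\beta\le b/z$. Write $y=bx$. We prove two lower bounds:
$$f(x)\ge\min(2y^+,0.99),\qquad f(x)\ge\beta+y+\frac{y^2-4y^4}{10}.\tag{22}$$

The function $f'(x)/b=e^{zx-x^2/2}$ is convex on $[0,z-1]$, an interval that contains $[0,1/z]$. It is increasing on $[0,z]$. So it is at least $\min(1+zx,2)$ on $[0,z]$. Integration gives, on that interval,
$$f(x)\ge\beta+2y-b/(2z)\ge2y .$$
At $x_1=0.495/b$ we have $x_1-z>2.9$, so $f(x_1)\ge0.99=2bx_1$. Concavity of $f$ on $[z,\infty)$ and monotonicity prove the first bound in (22).

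For the second bound, put $\Psi=f(x)-\beta-y$ and consider five ranges.

- If $0\le x\le1/z$, then $\Psi\ge bzx^2/2\ge y^2$.
- If $1/z\le x\le z$, then $\Psi\ge y-b/(2z)\ge y/2\ge y^2$.
- If $z\le x\le x_1$, then $\Psi\ge y-b/z\ge y/2\ge y^2$.
- If $x\ge x_1$, then $\Psi\ge0.93-y\ge(y^2-4y^4)/10$. This uses $y\le(y^4+3)/4$ and $y^2\le(y^4+1)/2$.
- If $x<0$, then $\Psi=b\int_0^{|x|}(1-e^{-zt-t^2/2})\,dt\ge0$, which suffices for $y\le-1/2$. For $|y|\le1/2$, the integrand is at least $t/(1+t)\ge bt$, so $\Psi\ge y^2/2$.

This proves (22).

We may assume $\mathbb EY^2>0$. Put $r^2=b^2\,\mathbb EY^4/\mathbb EY^2$. If $r\le1/2$, taking expectations in the second bound of (22) gives $\mathbb Ef(Y)\ge\beta$.

If $r>1/2$, we use a quartic minorant, following the fourth moment method of He, Zhang and Zhang (2010). The polynomial
$$Q(u)=u(u+1)^2(2-u)=2u+3u^2-u^4$$
satisfies $Q(u)\le\min(4u^+,4.85)$. With $s=r\sqrt{2/3}>0.408$, the first bound in (22) gives $f(x)\ge0.204\,Q(bx/s)$. Consequently,
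$$\mathbb Ef(Y)\ge0.204\cdot\frac94\cdot\frac{(\mathbb EY^2)^2}{\mathbb EY^4}\ge\frac{0.459}\kappa\ge\beta.\qquad\square$$

### B.5. Proof of Lemma 4

Put $y_c=t-u_c/\lambda_0$, so that $\mathbb P\{\Gamma+A\le y\}>\Phi(z)$. We first show that
$$\mathbb P\{\Gamma\le y\}\ge\Phi(z).\tag{23}$$

Suppose $\Gamma$ is nondegenerate. By (F2), the function $H(x)=\Phi^{-1}(\mathbb P\{\Gamma\le x\})$ is finite and concave on $\mathbb R^m$. If $b$ is a supergradient at $y$, then
$$\Phi(z)<\mathbb E\Phi(H(y-A))\le\mathbb E\Phi(H(y)-\langle b,A\rangle).$$
If $H(y)\le z$, this contradicts (4). So (23) holds.

For general $\Gamma$, add an independent $N(0,s^2I_m)$ vector and increase every $y_c$ by $\varepsilon>0$. The strict hypothesis persists for small $s$. Letting $s\to0$ and then $\varepsilon\to0$ gives (23).

The rest is a dilation argument of the kind used by Landau and Shepp (1970). Write $\Gamma_c=\langle v_c,g\rangle$, with $g$ standard Gaussian and $|v_c|\le1$. By (23), $y_c\ge z|v_c|$ for every $c$. Since $t\ge z$,
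$$\lambda't-u_c=y_c+(\lambda_0-1)y_c+(\lambda'-\lambda_0)t\ge y_c+(\lambda'-1)z|v_c| .$$
Thus the set $\{g:\langle v_c,g\rangle+u_c\le\lambda't\ \forall c\}$ contains the $(\lambda'-1)z$-neighborhood of $\{g:\langle v_c,g\rangle\le y_c\ \forall c\}$. By (23) and (F3), its Gaussian measure is at least $\Phi(\lambda'z)$. $\square$
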